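\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{re}[thm]{Remark}

\begin{document}

\title[The position of the maximum at Hurst index zero]{Selberg integrals and the position of the maximum of fractional Brownian motion at Hurst index zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the position of the maximum of log-correlated Gaussian processes on an interval, and prove the formula for its moments conjectured by Fyodorov and Le Doussal. We also show that the time of the maximum of fractional Brownian motion has the same limit law as the Hurst index tends to zero.
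\end{abstract}

\maketitle

\section{Introduction}

The time at which Brownian motion attains its maximum on $[0,1]$ obeys L\'evy's arcsine law. For fractional Brownian motion $B_H$ with $0<H<1$ and $H\ne1/2$, the corresponding law is unknown. Molchan \cite{Mo} found the persistence exponent, and Delorme and Wiese \cite{DW} computed a formal expansion around $H=1/2$. As $H\to0$, the rescaled process tends to a log-correlated field \cite{NR}, but only as a random distribution, and this gives no information on the maximum.

Fyodorov and Le Doussal \cite{FLD} predicted the moments of the position of the maximum for regularized log-correlated processes. They took the moments of the Selberg density with $n$ variables and exponent $2\hbar$, and continued them formally to $n=0$ and $\hbar=-\beta^2$, where $\beta$ is the inverse temperature. They then put $\beta=1$, following the freezing-duality conjecture of \cite{FLR}.

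The closest rigorous results concern Gaussian multiplicative chaos. Remy and Zhu \cite{RZ} found the law of its total mass on an interval. Their formulas allow one more insertion with a special exponent, which gives access to the lowest moments of the normalized chaos but not to all of them. On the circle, where the position of the maximum is uniform, Chhaibi and Najnudel \cite{CN} described the whole chaos measure. The low temperature phase was expressed through the critical chaos in \cite{MRV}. To our knowledge, the law predicted in \cite{FLD} has not been established. We establish it here.

Our starting point is Nagoya's work on the quantum Painlev\'e equations \cite{N}. There, as in Aomoto's proof of the Selberg formula \cite{Ao}, one integrates a total derivative and symmetrizes in the integration variables. The poles $1/(u_i-u_j)$ cancel, and a finite linear system for averages of symmetric polynomials remains. We apply these two steps directly to a random Gibbs measure. The resulting system is the one for the Selberg integral with $n=0$, and we prove that it has only one solution.

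For a centred Gaussian process $Y$ with stationary increments, we call $V(r)=\frac12\E(Y(x+r)-Y(x))^2$ its variogram. We treat the following two families.
\begin{enumerate}
\item[(A)] The smooth processes $Y_T$, as $T\to\infty$, with variograms
\[
V_T(r)=2\int_0^{e^T|r|}(1-\kappa(v))\frac{dv}{v}.
\]
Here $\kappa$ is smooth, even, nonnegative and positive definite, with $\kappa(0)=1$ and $\int_1^\infty\kappa(v)\,dv/v<\infty$.
\item[(B)] The processes $\sqrt{2/H}\,B_H$, as $H\to0$, with variograms $|r|^{2H}/H$.
\end{enumerate}
In both cases $V(r)-V(1)\to2\log|r|$. For example, $\kappa(v)=1/(1+v^2)$ gives $V_T(r)=\log(1+e^{2T}r^2)$. Up to normalization, this is the fractional Brownian motion with index zero of \cite{FKS}, which is used in \cite{FLD}. We also fix edge charges $a,b\ge0$ and put
\[
w(x)=a\log x+b\log(1-x).
\]

For a box $\square=(i,j)$ of a partition $\lambda$, with arm $A=\lambda_i-j$ and leg $L=\lambda'_j-i$, let
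\[
c_\square=(i-1)\beta+\frac{j-1}{\beta},\qquad
h_\square=\Bigl((L+1)\beta-\frac{A}{\beta}\Bigr)\Bigl(L\beta-\frac{A+1}{\beta}\Bigr).
\]
With $Q=\beta+1/\beta$, the continued Selberg moments are
\begin{equation}\label{mu}
\mu_k(\beta,a,b)=-k\sum_{|\lambda|=k}\ \prod_{\square\ne(1,1)}c_\square^2\ \prod_{\square\in\lambda}\frac{Q+a+c_\square}{(2Q+a+b+c_\square)\,h_\square}\qquad(k\ge1).
\end{equation}
Single terms may have poles at rational $\beta^2$. We shall see that the sum is regular for all $\beta>0$.

\begin{thm}\label{thm position}
In both cases {\rm(A)} and {\rm(B)}, the position of the maximum of $Y+w$ on $[0,1]$ converges in law. The $k$-th moment of the limit is $\mu_k(1,a,b)$ for every $k\ge1$.
\end{thm}

Case (A) is the conjecture of \cite{FLD} for the law of the position in the Gaussian models. Case (B) involves no regularization. Taking $a=b=0$ there, we get

\begin{cor}
The time $\tau_H$ of the maximum of $B_H$ on $[0,1]$ converges in law as $H\to0$, and $\E\tau_H^k\to\mu_k(1,0,0)$. In particular,
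\[
\operatorname{Var}\tau_H\to\frac{9}{100},\qquad \E\tau_H^4\to\frac{311}{1470}.
\]
\end{cor}

So the limit is not uniform, although on any fixed finite set of times the position of the maximum becomes uniform as $H\to0$.

Theorem \ref{thm position} follows from a statement at all temperatures. For a real polynomial $f$, define the free energies
\[
F_\beta(f)=\frac1\beta\log\int_0^1e^{\beta(Y+w+f)}dx,\qquad F_\infty(f)=\max_{[0,1]}\,(Y+w+f).
\]
We write $f_t=\sum_{j\ge1}t_jx^j$, where finitely many $t_j$ are nonzero. In Section 2 we define a formal series $U(t;Q,a,b)$ whose coefficients are rational in $Q,a,b$.

\begin{thm}\label{thm free}
Consider case {\rm(A)} with $0<\beta\le\infty$, or case {\rm(B)} with $\beta=\infty$. Then $\E[F_\beta(f_t)-F_\beta(0)]$ converges for every $t$. The limit is real analytic in $(t_1,\ldots,t_d)$ for each $d$, and its Taylor series at $0$ is $U(t;Q,a,b)$ with
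\[
Q=\begin{cases}\beta+1/\beta&(\beta\le1),\\ 2&(1\le\beta\le\infty).\end{cases}
\]
\end{thm}

Thus duality under $\beta\to1/\beta$ and freezing at $\beta=1$ hold for the response to a polynomial potential at every order.

The paper \cite{FLD} also predicts that the characteristic polynomial of the GUE behaves like the Gaussian model with $a=b=1$. For that model we obtain only a high temperature statement (Corollary \ref{cor gue}), and we do not prove the prediction for its maximum. Nor do we discuss the negative moments, or the correlation between the position and the value of the maximum.

Section 2 is algebraic: we introduce the linear system, prove uniqueness, and derive \eqref{mu}. In Section 3, we show that the limiting free energies solve this system, one case at a time.

\section{Moment formula}

We work with formal series in $t_1,t_2,\ldots$, graded by $\deg t_j=j$. Here $Q,a,b,s$ are complex parameters.

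\begin{dfn}
Let $\partial_j=\partial/\partial t_j$ for $j\ge1$, and let $\partial_0$ be multiplication by $s$. For $m\ge0$, set
\[
L_m=\sum_{j\ge1}jt_j\partial_{j+m}+\bigl((m+1)Q+a\bigr)\partial_m-\sum_{i=0}^m\partial_i\partial_{m-i}.
\]
Our linear system for a series $U$ with $U(0)=0$ is
\begin{equation}\label{system}
(L_m+b\,\partial_m)U=L_{m-1}U+\delta_{m,1}(Q+a-s)\qquad(m\ge1).
\end{equation}
\end{dfn}

\begin{re}
The $L_m$ are Virasoro generators in a free field realization. Their action on integrals of Selberg type is well known; see \cite{AMOS}.
\end{re}

The operator $L_m$ lowers the degree by $m$. Let $\Omega$ be the set of real $(Q,a,b,s)$ with $Q>0$ and $2Q+a+b>2s$.

\begin{prop}\label{prop unique}
Let $(Q,a,b,s)\in\Omega$. If a polynomial $v$ satisfies $(L_m+b\,\partial_m)v=0$ for all $m\ge1$, then $v$ is constant.
\end{prop}

\begin{proof}
We may assume that $v$ is real. Give $\R[t_1,t_2,\ldots]$ the positive definite inner product with $\|1\|=1$ and $\partial_j^*=jt_j/2$. Then
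\begin{align*}
\sum_{m\ge1}m\,\partial_m^*(L_m+b\,\partial_m)={}&\sum_{m\ge1}m\bigl((m+1)Q+a+b-2s\bigr)\partial_m^*\partial_m\\
&+\sum_{i,j\ge1}2i\,\partial_i^*\partial_j^*\partial_{i+j}-\sum_{i,j\ge1}(i+j)\,\partial_{i+j}^*\partial_i\partial_j .
\end{align*}
By symmetry in $i$ and $j$, we may replace $2i$ by $i+j$. The last two sums are then adjoint to each other, so they cancel in the quadratic form. Hence
\[
\sum_{m\ge1}m\bigl((m+1)Q+a+b-2s\bigr)\|\partial_mv\|^2=0 .
\]
All the coefficients are positive, so $\partial_mv=0$ for every $m$.
\end{proof}

\begin{thm}\label{thm system}
At each point of $\Omega$, the system \eqref{system} has exactly one solution. Its coefficients are rational functions of $(Q,a,b,s)$, regular on $\Omega$. For $s=0$ and $Q=\beta+1/\beta$, the coefficient of $t_k$ is $\mu_k(\beta,a,b)$.
\end{thm}

We denote the solution with $s=0$ by $U(t;Q,a,b)$.

We call $(Q,a,b,s)$ a Selberg point if
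\[
Q=\beta+1/\beta,\qquad s=n\beta,\qquad \hbar:=-\beta^2>0,\qquad \beta a>0,\qquad \beta b>0
\]
for some imaginary $\beta$ and some positive integer $n$. These points are Zariski dense in $\C^4$, even if $n$ is required to exceed a given bound. At such a point, let $[\,\cdot\,]_n$ be the average for the probability density on $[0,1]^n$ proportional to
\begin{equation}\label{selberg}
\prod_{i<j}|u_i-u_j|^{2\hbar}\prod_{i=1}^nu_i^{\beta a}(1-u_i)^{\beta b}.
\end{equation}
Throughout the paper we use, for $m\ge1$, the polynomials
\[
\xi(x)=x^m(1-x),\qquad K(x,y)=\frac{\xi(x)-\xi(y)}{x-y}.
\]
They satisfy $K(x,x)=\xi'(x)$ and
\begin{equation}\label{expand}
\begin{split}
\xi(f_t'+w')+Q\xi'={}&\sum_jjt_j(x^{j+m-1}-x^{j+m})+(mQ+a)x^{m-1}\\
&-\bigl((m+1)Q+a+b\bigr)x^m,\\
K(x,y)={}&\sum_{i+j=m-1}x^iy^j-\sum_{i+j=m}x^iy^j .
\end{split}
\end{equation}

\medskip
{\bf Proof of Theorem \ref{thm system}.}
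In terms of the homogeneous components $U_e$, with $U_0=0$, the system reads
\[
(L_m+b\,\partial_m)U_e=L_{m-1}U_{e-1}+\delta_{e,1}(Q+a-s)\qquad(1\le m\le e).
\]
The equations with $e\le d$ form a finite linear system, say in $N$ unknowns, whose entries are polynomials in the parameters. By Proposition \ref{prop unique}, applied to the lowest nonzero component of an element of the kernel, its matrix has rank $N$ on $\Omega$.

By Lemma \ref{lem selberg} below, the system is solvable at all Selberg points. So the minors of size $N+1$ of the augmented matrix vanish identically. It follows that there is exactly one solution wherever the rank is $N$, and that it is given by Cramer's rule. This proves the first two assertions.

Let $p_k=\sum_iu_i^k$. At a Selberg point of rank $N$, the coefficient of $t_k$ is $[p_k]_n/n$, again by Lemma \ref{lem selberg}. Let $J_\lambda$ be the Jack polynomials with parameter $\alpha=1/\hbar$, and let $n\ge k$. We use the expansion of $p_k$ from \cite[Chapter VI, \S10]{Mac} and Kadell's integral \cite{Kad}:
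\begin{align*}
p_k&=k\alpha\sum_{|\lambda|=k}\frac{\prod_{(i,j)\ne(1,1)}\bigl(\alpha(j-1)-(i-1)\bigr)}{\prod_{\square\in\lambda}(\alpha A+L+1)(\alpha A+L+\alpha)}\,J_\lambda,\\
[J_\lambda]_n&=\prod_{(i,j)\in\lambda}\bigl(n+\alpha(j-1)-(i-1)\bigr)\,\frac{\beta a+\hbar(n-i)+j}{\beta(a+b)+\hbar(2n-i-1)+j+1}.
\end{align*}
We have $\alpha(j-1)-(i-1)=-c_\square/\beta$ and $(\alpha A+L+1)(\alpha A+L+\alpha)=h_\square/\beta^2$. Therefore
\[
\frac{[p_k]_n}{n}=-k\sum_{|\lambda|=k}\ \prod_{\square\ne(1,1)}c_\square(c_\square-s)\prod_{\square\in\lambda}\frac{Q+a-s+c_\square}{(2Q+a+b-2s+c_\square)\,h_\square}.
\]
By density, the right side equals the coefficient of $t_k$ as a rational function of $(\beta,a,b,s)$. Setting $s=0$ gives \eqref{mu}. \qed

\begin{lem}\label{lem selberg}
At a Selberg point, let $Z=[\exp(\beta\sum_jt_jp_j)]_n$. Then $U=(Z-1)/s$ solves \eqref{system}.
\end{lem}

\begin{proof}
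Let $I$ be the product of \eqref{selberg} and $\exp(\beta\sum_if_t(u_i))$. Since $\xi(0)=\xi(1)=0$, the integral of $\sum_i\partial_{u_i}(\xi(u_i)I)$ vanishes. Symmetrization gives
\[
2\hbar\sum_{i\ne j}\frac{\xi(u_i)}{u_i-u_j}=\hbar\sum_{i,j}K(u_i,u_j)-\hbar\sum_i\xi'(u_i).
\]
As $1-\hbar=\beta Q$, we obtain
\[
\int\Bigl(\beta\sum_i\bigl(\xi(f_t'+w')+Q\xi'\bigr)(u_i)-\beta^2\sum_{i,j}K(u_i,u_j)\Bigr)I\,du=0 .
\]
For every $j\ge0$, inserting $\beta p_j$ in the integral amounts to applying $\partial_j$. By \eqref{expand}, the last identity is $(L_{m-1}-L_m-b\,\partial_m)Z=0$. It remains to note that $L_01=s(Q+a-s)$ and that $L_m1=0$ for $m\ge1$.
\end{proof}

\begin{exmp}
Let $s=0$, $R=2Q+a+b$ and $U=\mu_1t_1+\mu_2t_2+\frac12\chi t_1^2+\cdots$. The equations with $e\le2$ are
\[
R\mu_1=Q+a,\qquad \mu_2+R\chi=\mu_1,\qquad (R+Q)\mu_2-\chi=(R-b)\mu_1 .
\]
Hence
\[
\mu_2=\frac{Q+a}{R}\cdot\frac{R(R-b)+1}{R(R+Q)+1}.
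\]
For $Q=2$ and $a=b=0$, this is $17/50$. For $Q=2$ and $a=b=1$, the second moment of $2x-1$ is $13/49$. These are the values announced in \cite{FLD}.
\end{exmp}

\section{Relation to Gaussian processes}

From now on $a,b\ge0$ and $s=0$. For $0<\beta<\infty$, the Gibbs measure is the probability measure on $[0,1]$ proportional to $e^{\beta(Y+w+f)}dx$. We write $\la\,\cdot\,\ra_f$ for the average over independent samples $x,y$ from it. A function of one variable is evaluated at $x$.

Let $\Psi(t)=\E[F_\beta(f_t)-F_\beta(0)]$ and $f=f_t$. For $i,j\ge1$,
\[
\partial_j\Psi=\E\la x^j\ra_f,\qquad \partial_i\partial_j\Psi=\beta\,\E\la x^{i+j}-x^iy^j\ra_f .
\]
By \eqref{expand}, it follows that
\begin{equation}\label{dictionary}
\begin{split}
&(L_{m-1}-L_m-b\,\partial_m)\Psi+\delta_{m,1}(Q+a)\\
&\qquad=\E\la\xi(f'+w')+Q\xi'\ra_f-\beta\,\E\la\xi'-K\ra_f .
\end{split}
\end{equation}
The same holds for $\Psi=\beta^{-1}\E\log\int e^{\beta f_t}dG$, where $G$ is any random probability measure on $[0,1]$ and the brackets refer to the normalization of $e^{\beta f}dG$. Such a $\Psi$ is real analytic, because a small complex change of $t$ multiplies the integral by a factor uniformly close to $1$.

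We use two standard Gaussian formulas; see \cite[Chapter 1]{P}. If $Z$ is a continuous centred process, jointly Gaussian with $Y$, then integration by parts gives
\begin{equation}\label{ibp}
\E\la Z(x)\ra_f=\beta\,\E\bigl\la\operatorname{Cov}\bigl(Z(x),Y(x)-Y(y)\bigr)\bigr\ra_f .
\end{equation}
If two processes have variograms $V$ and $\widehat V$, then interpolation between them gives
\begin{equation}\label{compare}
|\E F_\beta(f)-\E\widehat F_\beta(f)|\le\frac\beta2\sup_{|r|\le1}|V(r)-\widehat V(r)| .
\end{equation}

The next lemma is the counterpart of Lemma \ref{lem selberg}.

\begin{lem}\label{lem ward}
For the processes in {\rm(A)} and {\rm(B)}, put $\omega(x,y)=\frac12(x-y)V'(x-y)$. Then
\begin{equation}\label{ward}
\E\bigl\la\xi(f'+w')+\beta^{-1}\xi'+\beta\,\omega K\bigr\ra_f=0 .
\end{equation}
\end{lem}

\begin{proof}
First let $Y$ be any smooth centred Gaussian process with stationary increments. Integrating the derivative of $\xi e^{\beta(Y+w+f)}$ over $[0,1]$, we get
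\[
\la\xi(Y'+f'+w')+\beta^{-1}\xi'\ra_f=0 .
\]
The covariance of $Y'(x)$ and $Y(x)-Y(y)$ is $V'(x-y)$, which is odd. By \eqref{ibp} and symmetrization in $x$ and $y$,
\[
\E\la\xi Y'\ra_f=\frac\beta2\,\E\bigl\la(\xi(x)-\xi(y))V'(x-y)\bigr\ra_f=\beta\,\E\la\omega K\ra_f .
\]

In case (B), apply this to the convolution of $Y$ with a smooth mollifier supported in $[-\eta,\eta]$. Its variogram satisfies $|V_\eta'(r)|\le C_H\max(|r|,\eta)^{2H-1}$, and $V_\eta'(r)\to V'(r)$ for $r\ne0$. The Gibbs measures converge in total variation as $\eta\to0$. So \eqref{ward} follows by dominated convergence.
\end{proof}

\subsection{The case {\rm(A)} with $\beta<\infty$}

We may write $Y_T=Y_0+X_T$, where $X_T$ is independent of $Y_0$ and is stationary with covariance $2\int_0^T\kappa(e^ur)\,du$. Put $m_T=2T-\frac32\log T$. When $\kappa$ has compact support, the following limits of measures on $\R$ are known.
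\begin{enumerate}
\item[(i)] For $\beta<1$, $e^{\beta X_T-\beta^2T}dx\to M_\beta$ almost surely \cite{Kah}.
\item[(ii)] $\sqrt T\,e^{X_T-T}dx\to M_1$ in probability \cite{DRSV1}, \cite{DRSV2}.
\item[(iii)] For $\beta>1$, $e^{T+\beta(X_T-m_T)}dx\to S_\beta$ in law \cite{MRV}. For some $C_\beta>0$ and all $\varphi\ge0$, the limit satisfies
\[
\E\bigl[e^{-S_\beta(\varphi)}\bigm|M_1\bigr]=\exp\bigl(-C_\beta M_1(\varphi^{1/\beta})\bigr).
\]
\end{enumerate}
For $\beta\le1$, the measure $M_\beta$ is almost surely locally finite, has no atoms, and charges every interval.

\medskip
{\bf Proof of Theorem \ref{thm free} in this case.}
Suppose first that $\kappa$ has compact support.

Let $\beta\le1$. By (i) and (ii), the Gibbs measure with $f=0$ converges in law to the probability measure $G_\beta$ on $[0,1]$ proportional to $e^{\beta(Y_0+w)}M_\beta$. Hence $\Psi$ converges to
\[
\Psi_\beta(t)=\frac1\beta\,\E\log\int e^{\beta f_t}dG_\beta .
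\]
In \eqref{ward} we have $\omega=1-\kappa(e^T(x-y))$. Since $G_\beta$ has no atoms, $\E\la1-\omega\ra_f\to0$. So \eqref{ward} holds for $G_\beta$ with $\omega=1$. This says that the right side of \eqref{dictionary} vanishes for $Q=\beta+1/\beta$. By Theorem \ref{thm system}, the Taylor series of $\Psi_\beta$ is $U(t;Q,a,b)$.

Let $\beta>1$ and $\varphi=e^{Y_0+w}1_{[0,1]}$. By (iii), the uniformly bounded variables $F_\beta(f)-F_\beta(0)$ converge in law to
\[
\beta^{-1}\log S_\beta(e^{\beta f}\varphi^\beta)-\beta^{-1}\log S_\beta(\varphi^\beta).
\]
Given $M_1$ and $Y_0$, the variable $S_\beta(e^{\beta f}\varphi^\beta)$ is distributed as $M_1(e^f\varphi)^\beta$ times a fixed positive stable variable, whose logarithm is integrable. So the conditional mean of the difference is $\log\int e^fdG_1$, and $\Psi\to\Psi_1$.

Now let $\kappa$ be general. Choose a compactly supported $\kappa_0$ as in (A), and put $\kappa_L(v)=\kappa(v)\kappa_0(v/L)$ for $L\ge1$. This kernel is again as in (A), and dominated convergence gives
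\[
\varepsilon_L=2\int_0^\infty|\kappa(v)-\kappa_L(v)|\frac{dv}v\to0\qquad(L\to\infty).
\]
The variograms for $\kappa$ and $\kappa_L$ differ by at most $\varepsilon_L$, for all $T$. The limit found above for $\kappa_L$ does not depend on $L$, since it is real analytic with a prescribed Taylor series. By \eqref{compare}, it is also the limit for $\kappa$. \qed

\begin{cor}\label{cor gibbs}
In case {\rm(A)} with $\beta<\infty$, we have $\E\la x^k\ra_0\to\mu_k(\min(\beta,1),a,b)$. More generally, each derivative of $\Psi$ at $0$ converges to that of $U$.
\end{cor}

\begin{proof}
In any finite set of variables, the functions $\Psi$ are holomorphic and bounded, uniformly in $T$, on a fixed complex neighbourhood of $0$. Apply Vitali's theorem.
\end{proof}

\subsection{The case {\rm(A)} with $\beta=\infty$}

Put $\widetilde F_\beta=F_\beta+T/\beta$.

\medskip
{\bf Proof of Theorem \ref{thm free} in this case.}
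The variables $\widetilde F_\beta(f)-\widetilde F_\beta(0)$ and $F_\infty(f)-F_\infty(0)$ are bounded by $\sup_{[0,1]}|f|$. By Lemma \ref{lem zero} below, the difference of their means tends to $0$ when $T\to\infty$ and then $\beta\to\infty$. For each $\beta>1$, the first mean tends to $\Psi_1$. Hence so does the second. \qed

\begin{lem}\label{lem zero}
For every $f$ and $\varepsilon>0$,
\[
\lim_{\beta\to\infty}\limsup_{T\to\infty}\,{\mathbb P}\bigl(|\widetilde F_\beta(f)-F_\infty(f)|>\varepsilon\bigr)=0 .
\]
\end{lem}

\begin{proof}
Let $\beta\ge2$ and $h=Y_T+w+f$. We drop $f$ from the notation. Constants $C$ do not depend on $\beta$ or $T$.

For $g=e^{\beta h}$ we have $\max g\le\int g+\int|g'|$, that is,
\begin{equation}\label{sobolev}
F_\infty\le F_\beta+\beta^{-1}\log\bigl(1+\beta\la|h'|\ra\bigr).
\end{equation}
Since $\operatorname{Var}Y_T'(x)\le Ce^{2T}$ and $|V_T'|\le Ce^T$, Gaussian integration by parts gives
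\begin{align*}
\E\la Y_T'(x)^2\ra&=\operatorname{Var}Y_T'(0)+\beta\,\E\la Y_T'(x)V_T'(x-y)\ra\\
&\le Ce^{2T}+C\beta e^T\bigl(\E\la Y_T'(x)^2\ra\bigr)^{1/2}.
\end{align*}
Thus $\E\la|Y_T'|\ra\le C\beta e^T$. If $a>0$, then $\int((1-x)g)'dx=0$, which yields
\[
a\la1/x\ra\le a+b+1+\la|Y_T'+f'|\ra .
\]
If $b>0$, the same bound holds for $b\la1/(1-x)\ra$. Therefore $\E\la|h'|\ra\le C\beta e^T$. By \eqref{sobolev} and Markov's inequality,
\[
{\mathbb P}(F_\infty-\widetilde F_\beta>\varepsilon)\le C\beta^2e^{-\beta\varepsilon}.
\]

For the other direction, note that $\beta\widetilde F_\beta\le(\beta-2)F_\infty+2\widetilde F_2$. Using this for $\beta$ and then for $4$, we get
\[
\widetilde F_\beta-F_\infty\le\frac2\beta(\widetilde F_2-F_\infty)\le\frac4\beta(\widetilde F_2-\widetilde F_4).
\]
So it suffices to show that $\widetilde F_p-m_T$ is tight as $T\to\infty$, for $p=2,4$. The function $Y_0+w+f$ does not depend on $T$. It is bounded above on $[0,1]$ and bounded below on $[\frac14,\frac34]$. We therefore need only the tightness of $\log N_T$, where
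\[
N_T=\int_Ie^{T+p(X_T-m_T)}dx
\]
and $I$ is one of these two intervals.

For the kernel $\kappa_L$, tightness follows from (iii). Call the corresponding integral $N_T^L$. The stationary fields for $\kappa$ and $\kappa_L$ have the same variance, and their covariances differ by at most $\varepsilon_L$. Gaussian interpolation gives, for all $\lambda>0$ and all $T$,
\[
\bigl|\E e^{-\lambda N_T}-\E e^{-\lambda N_T^L}\bigr|\le\frac{p^2}2\,\varepsilon_L\sup_{z\ge0}z^2e^{-z}.
\]
Since $\varepsilon_L$ is arbitrarily small, $\E e^{-\lambda N_T}$ tends to $1$ as $\lambda\to0$ and to $0$ as $\lambda\to\infty$, uniformly for large $T$. This is the tightness of $\log N_T$.
\end{proof}

\subsection{The case {\rm(B)}}

This case uses no result on multiplicative chaos. The value $Q=2$ will arise as the limit of $H\max Y$.

Adding a random constant to $Y$ changes neither $\Psi$ nor the Gibbs measure. We may therefore take $Y(x)=\sqrt{2/H}\,B_H(1+x)$. Below, $H$ is small, and constants do not depend on $H$ or $\beta$.

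\begin{prop}\label{prop bounds}
We have $\beta\,\E\la|x-y|\ra_f\le C$ for all $f$. For each $d$, the function $\Psi(t_1,\ldots,t_d)$ extends to an entire function, bounded on compact sets uniformly in $H$ and $\beta$.
\end{prop}

\begin{proof}
The variogram has the representation
\[
V(r)=c_H\int_0^\infty\frac{1-\cos pr}{p^{1+2H}}\,dp,\qquad c_H=\frac{2}{\Gamma(1-2H)\cos\pi H}.
\]
For small $H$ we have $c_Hp^{-1-2H}\ge(1+p^2)^{-1}$. So, up to a random constant, $Y$ has the law of $Z+W$. Here $Z$ is the Ornstein--Uhlenbeck process with covariance $\frac\pi2e^{-|r|}$, and $W$ is an independent continuous Gaussian process. By \eqref{ibp},
\[
\frac{\pi\beta}2\,\E\la1-e^{-|x-y|}\ra_f=\E\la Z\ra_f\le\E\max_{[0,1]}|Z| ,
\]
which gives the first assertion.

Polynomials belong to the Cameron--Martin space $H^1[0,1]$ of $Z$. Let ${\mathcal E}_t$ be the Cameron--Martin density of the shift $Z\mapsto Z+f_t$. It is the exponential of a Gaussian linear form in $t$ minus a deterministic quadratic form, and it does not involve $H$ or $\beta$. Let $F^{Z+W}$ and $F^W$ be the values of $F_\beta(0)$ for the processes $Z+W$ and $W$. As $F^W$ is independent of $Z$,
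\[
\Psi(t)=\E\bigl[(F^{Z+W}-F^W)({\mathcal E}_t-1)\bigr].
\]
The second assertion follows from $|F^{Z+W}-F^W|\le\max|Z|$.
\end{proof}

\medskip
{\bf Proof of Theorem \ref{thm free} in case (B).}
Now $\omega=|x-y|^{2H}$, and
\[
H\operatorname{Cov}\bigl(Y(x),Y(x)-Y(y)\bigr)=\omega+(1+x)^{2H}-(1+y)^{2H}=\omega+O(H|x-y|).
\]
By \eqref{ibp} and Proposition \ref{prop bounds},
\[
H\,\E\la\xi'Y\ra_f=\beta\,\E\la\omega\,\xi'\ra_f+O(H).
\]
The polynomial $D=\frac12(\xi'(x)+\xi'(y))-K$ is symmetric and vanishes on the diagonal, so $D=O((x-y)^2)$. Since $0\le1-\omega\le2H\log(1/|x-y|)$, we have $(1-\omega)D=O(H|x-y|)$. Hence
\begin{align*}
\beta\,\E\la\omega K\ra_f&=\beta\,\E\la\omega\,\xi'\ra_f-\beta\,\E\la\omega D\ra_f\\
&=H\,\E\la\xi'Y\ra_f-\beta\,\E\la\xi'-K\ra_f+O(H).
\end{align*}
Substituting this in \eqref{ward}, we obtain
\begin{equation}\label{approx}
\E\bigl\la\xi(f'+w')+(\beta^{-1}+HY)\xi'\bigr\ra_f-\beta\,\E\la\xi'-K\ra_f=O(H).
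\end{equation}

As $\beta\to\infty$, $\E F_\beta(f)$ increases to $\E F_\infty(f)$. By Dini's theorem, the convergence is uniform on the compact set of functions with $f(0)=0$ and Lipschitz constant at most $1/H$. We choose $\beta=\beta(H)\ge1/H$ so that, on this set,
\begin{equation}\label{choice}
0\le\E F_\infty(f)-\E F_\beta(f)\le H .
\end{equation}

We claim that $\E\la|HY-2|\ra_f\to0$ for each fixed $f$. Let $Y^*=\max_{[0,1]}Y$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}Y^*\le\max_x\operatorname{Var}Y(x)\le C/H$. Together with Lemma \ref{lem max} below, this shows that $\E|HY^*-2|\to0$. Next, the Gibbs measure has nonnegative relative entropy with respect to $dx$, so $\la Y+w+f\ra_f\ge F_\beta(f)$. Using $w\le0$, \eqref{choice} and self-similarity, we find
\[
\E\la Y\ra_f\ge\E\max_{[1/4,3/4]}Y-C_f=2^{-H}\,\E Y^*-C_f .
\]
Thus $H\,\E\la Y^*-Y\ra_f\to0$, and the claim follows.

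By the claim and \eqref{approx}, the right side of \eqref{dictionary} with $Q=2$ tends to $0$ for every $t$. By Proposition \ref{prop bounds} and Montel's theorem, each sequence $H\to0$ has a subsequence along which $\Psi$ converges locally uniformly on every $\C^d$. The limit is entire and solves \eqref{system}. By Theorem \ref{thm system}, it is the sum of the series $U(t;2,a,b)$. So the whole family converges, and \eqref{choice} transfers the limit to $\E[F_\infty(f_t)-F_\infty(0)]$. \qed

\medskip
The order $H^{-1/2}$ of $\E\max B_H$ was found in \cite{BMNZ}. We need the constant. It comes from a comparison with the tree models studied in \cite{BK}.

\begin{lem}\label{lem max}
We have $H\,\E Y^*\to2$ as $H\to0$.
\end{lem}

\begin{proof}
Let $N\ge2$ and $0<q<1$. Attach independent standard Gaussian variables $g(d_1,\ldots,d_j)$ to the finite words in $\{0,\ldots,N-1\}$. For digit sequences $d$ with $d_j=0$ for $j>J$, put
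\[
\Theta(d)=\sum_{j\ge1}\sigma_j\,g(d_1,\ldots,d_j),\qquad\sigma_j=q^{j-1}\sqrt{(1-q^2)/H}.
\]
If $d$ and $d'$ first differ at the index $j$, then $\E(\Theta(d)-\Theta(d'))^2=2q^{2(j-1)}/H$.

For the upper bound, take $N=2$, $q=2^{-H}$ and $x(d)=\sum_jd_j2^{-j}$. Then $|x(d)-x(d')|\le2^{1-j}$, so the Sudakov--Fernique inequality gives $\E\max_dY(x(d))\le\E\max_d\Theta(d)$. Write $\Theta=\sum_j(\sigma_j-\sigma_{j+1})\Sigma_j$, where $\Sigma_j(d)$ is the sum of the first $j$ Gaussian variables along $d$. There are at most $2^j$ such sums, each of variance $j$, so $\E\max\Sigma_j\le j\sqrt{2\log2}$. Letting $J\to\infty$, we get
\[
\E Y^*\le\sqrt{2\log2}\,\sum_j\sigma_j=\frac{2+o(1)}H .
\]

For the lower bound, take $q=(2N)^{-H}$ and $x(d)=\sum_j2d_j(2N)^{-j}$. Then $|x(d)-x(d')|\ge(2N)^{-j}$, and the same inequality gives $\E Y^*\ge q\,\E\max\Theta$. Let $e_N$ be the expected maximum of $N$ independent standard Gaussian variables. Choosing the best digit at each step, we get $\E\max\Theta\ge e_N\sum_{j\le J}\sigma_j$. Hence
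\[
\liminf_{H\to0}H\,\E Y^*\ge e_N\sqrt{2/\log(2N)} .
\]
The right side tends to $2$ as $N\to\infty$, because $e_N\sim\sqrt{2\log N}$.
\end{proof}

\subsection{The position of the maximum}

All cases of Theorem \ref{thm free} are now proved.

\medskip
{\bf Proof of Theorem \ref{thm position}.}
Let $x^*$ be a point where $Y+w$ is maximal. For real $\lambda$,
\[
\lambda\,(x^*)^k\le F_\infty(\lambda x^k)-F_\infty(0).
\]
By Theorems \ref{thm free} and \ref{thm system}, the mean of the right side has a limit of the form $\lambda\mu_k(1,a,b)+O(\lambda^2)$. Dividing by $\lambda$ and letting $\lambda\to0$ from both sides, we obtain $\E(x^*)^k\to\mu_k(1,a,b)$. On $[0,1]$, convergence of all moments implies convergence in law. \qed

\medskip
Finally, let ${\mathcal H}_N$ be an $N\times N$ GUE matrix with limiting spectrum $[-1,1]$, and put $P_N(x)=|\det({\mathcal H}_N-(2x-1))|^{2\beta}$.

\begin{cor}\label{cor gue}
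Let $0<\beta<1/\sqrt2$, and let $G^N$ be the probability measure on $[0,1]$ proportional to $e^{\beta w}(P_N/\E P_N)\,dx$. Then $\E\int x^kdG^N\to\mu_k(\beta,a,b)$ as $N\to\infty$.
\end{cor}

\begin{proof}
By \cite[Theorem 1.1]{BWW}, the measures $(P_N/\E P_N)\,dx$ on $(0,1)$ converge in law to the chaos with parameter $\beta$ of the field with covariance $-2\log(4|x-y|)$. They have mean $dx$, so no mass is lost at the endpoints. Modulo additive constants, this field has the law of $\lim_TY_T$. Subcritical chaos can be recovered from the field by mollification \cite{B}. For this field and for $\lim_TX_T$, the mollified variance does not depend on $x$. Hence $G^N$ converges in law to $G_\beta$, whose mean moments are given by Corollary \ref{cor gibbs}.
\end{proof}

\end{document}
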